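\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks]{hyperref}
\parskip\medskipamount
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{notation}{Notation}
\newcommand{\R}{\mathbb R}
\newcommand{\bH}{\mathbb H}
\newcommand{\bT}{\mathbb T}
\newcommand{\sH}{\mathcal H}
\newcommand{\sA}{\mathcal A}
\newcommand{\dif}{\,\mathrm d}
\DeclareMathOperator{\dv}{div}

\title{\bf Failure of Yau's finite dimensionality property for
$p$-harmonic functions under nonnegative curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
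Yau conjectured, and Colding and Minicozzi proved, that on a complete manifold with nonnegative Ricci curvature the harmonic functions of a fixed polynomial growth form a finite dimensional space. We show that the analogous statement for the $p$-Laplacian is false. For every $1<p<2$ we construct a complete smooth metric on $\R^4$, with positive sectional curvature and bi-Lipschitz to the flat metric, whose $p$-harmonic functions of a fixed polynomial growth contain an isometric copy of the Banach space $c_0$. For every $p>2$ we obtain an infinite dimensional family on a three-dimensional normed space. Hence, for every $p\ne2$, the hypotheses that give the elliptic Harnack inequality for $p$-energy forms do not give finite dimensionality.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper is about the size of the set of entire solutions of equations of $p$-Laplace type. On $\R^n$, a harmonic function satisfying
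\begin{equation}\label{e.growth}
 |u(x)|\le C_u\,(1+d(o,x))^{\gamma}\quad\text{for all }x
\end{equation}
is a polynomial, so for fixed $\gamma$ these functions form a finite dimensional space. Yau \cite{Yau87} conjectured that the dimension is finite on every complete manifold with nonnegative Ricci curvature. Colding and Minicozzi \cite{CM97} proved this, and bounds of the optimal order $\gamma^{n-1}$ were obtained in \cite{CM98,Li97}. In \cite{CM97} curvature enters only through volume doubling and the Poincar\'e inequality, which are also the hypotheses of Moser's Harnack inequality. For this reason the theorem extends to singular spaces \cite{Hua11} and to groups of polynomial growth \cite{Kle10}. Some finer Euclidean properties do fail under nonnegative Ricci curvature \cite{Don01,KM26}, but in those examples the dimension is still finite.

The Harnack inequality does not depend on linearity. It holds for $p$-harmonic functions under doubling and Poincar\'e inequalities \cite{HKM,CHS01}, and the Cheng--Yau gradient estimate holds for all $1<p<\infty$ \cite{KN09,WZ11}. Chen and Yu \cite[Theorem 1.1]{CY25} proved the strong elliptic Harnack inequality for mixed local and nonlocal $p$-energy forms on metric measure spaces. They assume volume doubling (VD), reverse doubling (RVD), a Poincar\'e inequality (PI), a cutoff Sobolev inequality (CS), and two conditions (TJ), (UJS) on the jump measure. For local forms, Eriksson-Bique \cite{Eri26} has since replaced (CS) by a capacity bound. Moreover, $p$-harmonic functions of polynomial growth are plentiful: homogeneous ones are constructed in \cite{Kro73,Aro86,KS26}, and by \cite{Run26} solutions of polynomial growth can replace harmonic polynomials in Runge's theorem.

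It is therefore natural to ask whether finite dimensionality also holds for $p\ne2$, either under the hypotheses of the Harnack inequality or under Yau's original curvature hypothesis. Write $\sH^p_\gamma$ for the set of entire $p$-harmonic functions satisfying \eqref{e.growth}, with the topology of locally uniform convergence. For $p\neq 2$ it need not be a linear space. We call it \emph{infinite dimensional} if it contains a homeomorphic copy of $[0,1]^m$ for every $m$. For $p=2$ this is the usual notion.

Our first main result gives a negative answer, even under positive sectional curvature. As usual, $c_0$ is the space of real sequences tending to zero, with the supremum norm.

\begin{theorem}\label{t.main}
Let $1<p<2$ and $\gamma=8+\frac{36}{2-p}$. There is a complete smooth Riemannian metric $\tilde g$ on $\R^4$, with positive sectional curvature and bi-Lipschitz to the Euclidean metric, and there is a map $c\mapsto v_c$ from $c_0$ into $\sH^p_\gamma(\R^4,\tilde g)$, such that
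\begin{equation}\label{e.iso}
 \sup_{\R^4}|v_c-v_{c'}|=\|c-c'\|_\infty\quad\text{for all }c,c'\in c_0 .
\end{equation}
In particular, $\sH^p_\gamma(\R^4,\tilde g)$ is infinite dimensional.
\end{theorem}

\begin{remark}
\begin{enumerate}[(a),leftmargin=*]
\item Products with $\R^{n-4}$ give examples with nonnegative sectional curvature and Euclidean volume growth in every dimension $n\ge4$.
\item The manifold is the graph of a smooth convex Lipschitz function. It is fixed, as is $\gamma$, so it is finiteness itself that fails, and not only a uniform bound.
\item Bounded $p$-harmonic functions on this manifold are constant. Nevertheless, all the functions $v_c$ lie at bounded distance from one another.
\end{enumerate}
\end{remark}

Our second main result treats $p>2$, where an equation with constant coefficients suffices. Let $\bT=\R/\mathbb Z$ and $\mathcal K=\{f\in C^2(\bT):|f'|\le1,\ |f''|\le1\}$.

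\begin{theorem}\label{t.large}
Let $p>2$, and consider on $\R^3=\R^2_x\times\R_y$ the energy
\begin{equation}\label{e.form}
 \mathcal E(v)=\int_{\R^3}\big(|\nabla_xv|^p+|\partial_yv|^p\big)\dif x\dif y .
\end{equation}
There are $\gamma<\infty$ and entire solutions $v_f$, $f\in\mathcal K$, of its Euler--Lagrange equation which satisfy \eqref{e.growth} and
\[
 \sup_{\R^3}|v_{f_1}-v_{f_2}|=\sup_{\bT}|f_1-f_2|\quad\text{for all }f_1,f_2\in\mathcal K.
\]
In particular, the corresponding set $\sH^p_\gamma$ is infinite dimensional.
\end{theorem}

The energy \eqref{e.form} is the $p$-Dirichlet energy of a normed space. Such a space has nonnegative Ricci curvature in the sense of the condition $\mathrm{CD}(0,3)$; see the concluding chapter of \cite{Vil09}. It is not Riemannian. We make no claim about Riemannian manifolds of nonnegative Ricci curvature when $p>2$ or $n\le3$. For $p$-energy forms, the two theorems settle the question for every exponent.

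\begin{corollary}\label{c.forms}
For every $p\in(1,\infty)\setminus\{2\}$ there is a strongly local $p$-energy form which satisfies all the hypotheses of \cite[Theorem 1.1]{CY25} at all scales, with scale function $r^p$, and for which
\begin{enumerate}[\rm(1),leftmargin=*]
\item $\sH^p_\gamma$ is infinite dimensional for some $\gamma$;
\item nonnegative differences of two harmonic functions satisfy no scale invariant Harnack inequality.
\end{enumerate}
\end{corollary}

Here is the idea of Theorem \ref{t.main}. A small perturbation of a $p$-harmonic function $U$ solves an equation with conductivity about $|\nabla U|^{p-2}$. When $p<2$, a region where $U$ grows quickly acts as an insulator, and a region where $\nabla U$ is very small acts as a good conductor. We build a convex cone with infinitely many sharp edges, and a solution $U$ which vanishes to high order on these edges and grows quickly between them. For perturbations of $U$, each edge then behaves like a separate nonparabolic end, along which a limit can be prescribed. The manifold itself has only one end.

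Several ingredients have known models. Prescribing limits on nonparabolic ends is classical; see \cite{LT92}. Convex hypersurfaces whose singular set is a prescribed closed subset of a curve appear in Li and Naber \cite{LN20}. The comparison of a solution in a cone with its dilates follows Tolksdorf \cite{Tol83}. The energy of a perturbation is measured by a shifted power function as in \cite{DE08}.

Section \ref{s.pre} collects standard facts and the planar homogeneous solutions. Section \ref{s.cone} constructs the cone and the function $U$. Theorem \ref{t.main} is proved in Section \ref{s.main}, and Theorem \ref{t.large} and Corollary \ref{c.forms} in Section \ref{s.large}. Appendix \ref{s.app} lists some elementary inequalities.

\begin{notation}
\begin{enumerate}[(1),leftmargin=*]
\item Norms, gradients, balls and integrals are Euclidean unless stated otherwise. We write $B_R=B(0,R)$, and $\fint$ denotes an average.
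\item Positive constants $C,c$ may change from line to line. Subscripts record dependence on a varying parameter.
\item For a Lipschitz function $N$ on $\R^n$, $g_N=I+\nabla N\otimes\nabla N$ is the metric induced on its graph.
\end{enumerate}
\end{notation}

\section{Preliminaries}\label{s.pre}

\subsection{Equations of \texorpdfstring{$p$}{p}-Laplace type}

Let $g$ be a measurable field of symmetric matrices with $I\le g\le\Lambda I$. Put
\[
 \sA_g(\xi)=\sqrt{\det g}\;\langle g^{-1}\xi,\xi\rangle^{(p-2)/2}g^{-1}\xi .
\]
A continuous function $u\in W^{1,p}_{\rm loc}$ is \emph{$p$-harmonic for $g$} if $\dv\sA_g(\nabla u)=0$ weakly. We use the following facts from \cite[Chapters 3 and 6]{HKM}. They apply equally to the Euler--Lagrange equation of \eqref{e.form}.
\begin{enumerate}[(P1),leftmargin=*]
\item The Dirichlet problem in a bounded open set with $W^{1,p}$ data has a unique solution. For Lipschitz domains and Lipschitz data it is continuous up to the boundary. Sub- and supersolutions obey the comparison principle.
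\item The Caccioppoli inequality, the local $L^p$--$L^\infty$ estimate, the Harnack inequality and the interior H\"older estimate hold in scale invariant form, with constants depending only on $n,p,\Lambda$.
\item A locally bounded sequence of solutions has a subsequence converging locally uniformly to a solution.
\end{enumerate}
We also use Hopf's lemma in the following form.
\begin{enumerate}[(P4),leftmargin=*]
\item Let $g$ be smooth in an open set $\Omega$, and let $y$ be a coordinate function. If $u$ is $p$-harmonic in $\Omega$ and positive on $\Omega\cap\{y>0\}$, then $u\ge c_Ky$ on each compact set $K\subset\Omega\cap\{y\ge0\}$.
\end{enumerate}
To see this, fix a small $d>0$ and take points $z_0$ near $K$ with $y(z_0)=d$. For large $\mu$, the function $e^{-\mu|z-z_0|^2}-e^{-\mu d^2}$ is a subsolution in $\{d/2<|z-z_0|<d\}$. By comparison, a fixed multiple of it lies below $u$ there.

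\subsection{Homogeneous solutions in the plane}

These solutions are due to Krol' \cite{Kro73} and Aronsson \cite{Aro86}. We recall the construction because we need its formulas. Let $(\varrho,\varphi)$ be polar coordinates.

\begin{lemma}\label{l.plane}
Let $1<p<\infty$. There is a continuous, strictly decreasing bijection $\alpha:(1,\infty)\to(0,\pi/2)$ with the following property. For each $k>1$ there is a smooth, even, $4\alpha(k)$-periodic function $\omega_k$ such that
\[
 \omega_k(0)=1,\qquad \omega_k>0\text{ on }(-\alpha(k),\alpha(k)),\qquad\omega_k(\pm\alpha(k))=0,
\]
and $\varrho^k\omega_k(\varphi)$ is locally $p$-harmonic, with nonvanishing gradient, for $\varrho>0$.
\end{lemma}

\begin{proof}
Put $\kappa=(k-1)(p-2)$ and $D(\psi)=1+(p-2)\sin^2\psi$. Solve
\begin{equation}\label{e.ode}
 \psi'=k+\frac{\kappa\cos^2\psi}{D(\psi)},\qquad
 \frac{F'}{F}=\frac{\kappa\sin\psi\cos\psi}{D(\psi)},\qquad\psi(0)=0,\quad F(0)=k,
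\end{equation}
and let $\omega_k=k^{-1}F\cos\psi$. Then $\omega_k'=-F\sin\psi$, so $V=\varrho^k\omega_k$ satisfies
\begin{equation}\label{e.gradV}
 \nabla V=\varrho^{k-1}F\,(\cos\psi\;e_\varrho-\sin\psi\;e_\varphi)\ne0 .
\end{equation}
Up to a positive factor, $\dv(|\nabla V|^{p-2}\nabla V)$ equals
\[
 (\kappa+k)\cos\psi-(p-1)\frac{F'}F\sin\psi-\psi'\cos\psi ,
\]
which vanishes by \eqref{e.ode}. Since $D\psi'=k(p-1)-(p-2)\cos^2\psi>0$, the odd function $\psi$ is increasing. It reaches $\pi/2$ at
\[
 \alpha(k)=\int_0^{\pi/2}\frac{D(\psi)\dif\psi}{k(p-1)-(p-2)\cos^2\psi}.
\]
This function of $k$ has the stated properties. Finally, $\mathrm d\log F/\mathrm d\psi$ is odd and $\pi$-periodic in $\psi$. Hence $F$ is an even, $\pi$-periodic function of $\psi$, and the assertions about $\omega_k$ follow.
\end{proof}

\section{A convex cone with infinitely many sharp edges}\label{s.cone}

In this section and the next, $1<p<2$ is fixed and
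\begin{equation}\label{e.param}
 k=4+\frac{36}{2-p},\qquad a=\frac{2-p}{4},\qquad\text{so that }a(k-4)=9 .
\end{equation}

\subsection{The cone}

Write $z=(x,\zeta)\in\R^2\times\R^2$ and $\zeta=(r\cos\theta,r\sin\theta)$. Let $e=(1,0)$ and $\bH=\{z:\zeta_1>0\}$. A function is called \emph{odd} if it is odd in $\zeta_1$. Choose $L>0$ with
\[
 \frac{\pi}{2\sqrt{1+L^2}}=\alpha(k),
\]
and put $N_0=Lr$ and $g_0=g_{N_0}$. In the coordinates $\varrho=\sqrt{1+L^2}\,r$ and $\varphi=\theta/\sqrt{1+L^2}$,
\begin{equation}\label{e.model}
 g_0=|\mathrm dx|^2+\mathrm d\varrho^2+\varrho^2\mathrm d\varphi^2,\qquad \bH=\{\varrho>0,\ |\varphi|<\alpha(k)\}.
\end{equation}
This model has one sharp edge, the plane $\{\zeta=0\}$. We bend it slightly and round it off outside infinitely many sectors.

Let $I_j=[4^{-j},2\cdot4^{-j}]$ for $j\ge1$. Choose $\beta\in C^\infty(\R)$ whose zero set is exactly $\{0\}\cup\bigcup_jI_j$, and set
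\[
 b(z)=|z|\,\beta(x_1/|z|),\qquad b(0)=0 .
\]
After multiplying $\beta$ by a small constant, we may assume that $|\nabla b|\le1$ and that $|z|+tb(z)$ is convex for all $|t|\le1$. Indeed, the Hessian of this function annihilates $z$, and on $z^\perp$ it equals $|z|^{-1}\big(I+O(\|\beta\|_{C^2[-1,1]})\big)$. For $\delta\in(0,1)$ define
\begin{equation}\label{e.N}
 N(z)=2\delta|z|+\sqrt{L^2r^2+\delta^2b(z)^2},\qquad g=g_N .
\end{equation}
The function $N$ is positively homogeneous of degree one, even in $\zeta_1$, and $(L+3)$-Lipschitz. So the constants in (P2) for $g$ depend only on $p$. The metric $g$ is smooth wherever $\zeta\ne0$ or $b\ne0$. Moreover,
\begin{equation}\label{e.convex}
 N-\delta|z|=\sup\big\{t_1Lr+\delta(|z|+t_2b):\ t_1\ge0,\ t_1^2+t_2^2\le1\big\}\quad\text{is convex.}
\end{equation}

\subsection{Decay at the vertex and at the edges}

Given $H\ge2$, write
\[
 Q(x_0,\ell)=\{|x-x_0|\le2H\ell,\ r\le2\ell\}.
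\]
We call $(x_0,\ell)$ \emph{admissible} if $|x_0|\le2H\ell$, or if $b\equiv0$ on $Q(x_0,\ell)$.

\begin{lemma}\label{l.step}
There are $s\in(0,\frac12)$, $H\ge2$ and $\delta\in(0,1)$ with the following property. Let $(x_0,\ell)$ be admissible. Let $u$ be $p$-harmonic for $g$ near $Q(x_0,\ell)$, odd, and nonnegative in $\bH$. Then
\begin{align}
 \max_{r\le2s\ell}|u(x_0,\zeta)|&\le s^{k-3}\max_{Q(x_0,\ell)}|u|,\label{e.up}\\
 u(x_0,s\ell e)&\ge s^{k+3}\min_{|x-x_0|\le2H\ell}u(x,\ell e).\label{e.low}
\end{align}
\end{lemma}

\begin{proof}
Replace $u$ by $u(x_0+\ell x,\ell\zeta)$. This function is $p$-harmonic near $Q=Q(0,1)$ for the metric
\[
 \hat g(x,\zeta)=g(x+x_0/\ell,\zeta).
\]

\emph{Step 1: choice of $s$.} Define
\[
 W_1=\big(r^{k-1}\omega_{k-1}(\varphi)\big)^{\frac{k-2}{k-1}}\quad(|\varphi|\le\alpha(k)),\qquad
 W_2=\big(r^{k+1}\omega_{k+1}(\varphi)\big)^{\frac{k+2}{k+1}}\quad(|\varphi|\le\alpha(k+1)).
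\]
By \eqref{e.model} and Lemma \ref{l.plane}, these are a strictly concave and a strictly convex power of $p$-harmonic functions for $g_0$ without critical points. Wherever they are positive, their gradients are therefore nonzero and
\begin{equation}\label{e.strict}
 \dv\sA_{g_0}(\nabla W_1)<0,\qquad\dv\sA_{g_0}(\nabla W_2)>0 .
\end{equation}
Since $\alpha(k)<\alpha(k-1)$, there is $C_1\ge1$ with
\[
 C_1^{-1}r^{k-2}\le W_1\le C_1r^{k-2},\qquad W_2\le C_1r^{k+2}.
\]
Since $\alpha(k+1)<\alpha(k)$, the Harnack inequality in $B((x,0),2)\cap\bH$ gives
\begin{equation}\label{e.harn}
 u(x,\zeta)\ge c_1\,u(x,e)\,W_2(\zeta)\qquad(|x|\le H,\ r=1,\ |\varphi|\le\alpha(k+1)).
\end{equation}
Since $u(x,0)=0$, the H\"older estimate in $B((x,0),2)$ gives
\begin{equation}\label{e.hold}
 |u(x,\zeta)|\le C_2r^{\nu}\max_Q|u|\qquad(|x|\le H,\ r\le1).
\end{equation}
The positive constants $C_1,C_2,c_1,\nu$ depend only on $p$. Fix $s\in(0,\frac12)$, and then $r_0\in(0,s)$, so that
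\[
 C_1^2(2s)^{k-2}\le\tfrac12s^{k-3},\qquad s\le\tfrac12c_1,\qquad C_2r_0^\nu\le\tfrac12s^{k-3}.
\]

\emph{Step 2: choice of $H$ and $\delta$.} Consider
\[
 \overline W=C_1W_1+\tfrac12s^{k-3}+\frac{|x|^2}{H^2},\qquad
 \underline W=W_2-\tfrac12s^{k+2}-C_1\frac{|x|^2}{H^2}
\]
on the respective compact sets
\begin{align*}
 K_1&=\{|x|\le H,\ r_0\le r\le1,\ |\varphi|\le\alpha(k)\},\\
 K_2&=\{|x|\le H,\ r\le1,\ |\varphi|\le\alpha(k+1),\ W_2\ge\tfrac12s^{k+2}\}.
\end{align*}
In each set, $\zeta$ ranges over a compact set which is independent of $H$ and on which the corresponding $W_i$ is positive. The first two derivatives of $|x|^2/H^2$ tend to zero uniformly on $\{|x|\le H\}$ as $H\to\infty$, and $g_0$ does not depend on $x$. By \eqref{e.strict} we can fix $H$ so large that $\overline W$ is a strict classical supersolution on $K_1$ and $\underline W$ is a strict classical subsolution on $K_2$, both with nonvanishing gradient. This remains true for every metric that is sufficiently $C^1$-close to $g_0$ on $K_1\cup K_2$.

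As $\delta\to0$, we have $\hat g\to g_0$ in $C^1(K_1\cup K_2)$, uniformly over admissible pairs. If $|x_0|\le2H\ell$, this holds because $N\to N_0$ in $C^2$ on compact subsets of $\{\zeta\ne0\}$. If $b\equiv0$ on $Q(x_0,\ell)$, it holds because $\nabla N-\nabla N_0=2\delta z/|z|$ there, and the derivative of $z/|z|$ is bounded by $C/r$. Fix $\delta$ so small that both barriers are valid for $\hat g$.

\emph{Step 3: comparison.} For \eqref{e.up} we may assume $\max_Q|u|=1$. We have $\overline W\ge1$ where $r=1$ or $|x|=H$. Also $u=0$ where $|\varphi|=\alpha(k)$, and $|u|\le\frac12s^{k-3}$ where $r\le r_0$, by \eqref{e.hold}. Hence $u\le\overline W$ on $\partial K_1$, and so on $K_1$. For $x=0$ and $r\le2s$ we obtain, using oddness,
\[
 |u|\le C_1^2(2s)^{k-2}+\tfrac12s^{k-3}\le s^{k-3}.
\]
For \eqref{e.low}, let $m=\min_{|x|\le 2H}u(x,e)$. On the part of $\partial K_2$ where $r=1$ we have $u\ge c_1m\underline W$, by \eqref{e.harn}. On the rest of $\partial K_2$ we have $\underline W\le0\le u$. Thus $u\ge c_1m\underline W$ on $K_2$. Since $W_2(se)=s^{k+2}$, this gives $u(0,se)\ge\frac12c_1ms^{k+2}\ge s^{k+3}m$.
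\end{proof}

From now on $s,H,\delta$, and therefore $g$, are fixed.

\begin{corollary}\label{c.iter}
Let $Z=\{|x-x_*|\le4H\ell,\ r\le2\ell\}$, and suppose that $x_*=0$ or that $b\equiv0$ on $Z$. Let $u$ be $p$-harmonic for $g$ near $Z$, odd, and nonnegative in $\bH$. Then, for $0<t\le\ell$,
\[
 c\Big(\frac t\ell\Big)^{k+3}\min_{|x-x_*|\le4H\ell}u(x,\ell e)\ \le\ \sup_{B((x_*,0),t)}|u|\ \le\ C\Big(\frac t\ell\Big)^{k-3}\max_Z|u| .
\]
\end{corollary}

\begin{proof}
Put $\ell_i=s^i\ell$ and $Z_i=\{|x-x_*|\le4H\ell_i,\ r\le2\ell_i\}$. If $|x_0-x_*|\le4H\ell_{i+1}$, then $|x_0-x_*|\le2H\ell_i$. So $Q(x_0,\ell_i)\subset Z_i$ and $(x_0,\ell_i)$ is admissible. Lemma \ref{l.step} yields
\[
 \max_{Z_{i+1}}|u|\le s^{k-3}\max_{Z_i}|u|,\qquad m_{i+1}\ge s^{k+3}m_i,
\]
where $m_i=\min_{|x-x_*|\le4H\ell_i}u(x,\ell_ie)$. Iterate, and choose $i$ with $\ell_{i+1}<t\le\ell_i$.
\end{proof}

\subsection{An entire solution on the cone}

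\begin{proposition}\label{p.U}
There is an odd function $U$, $p$-harmonic for $g$ in $\R^4$ and positive in $\bH$, such that
\begin{align}
 |U(z)|&\le C(1+|z|)^{k+4}&&\text{for all }z,\label{e.U1}\\
 U(Rz)&\ge cR^{k-3}U(z)&&\text{for all }z\in\bH,\ R>1,\label{e.U2}\\
 \langle z,\nabla U(z)\rangle&\ge cU(z)&&\text{for a.e. }z\in\bH.\label{e.U3}
\end{align}
\end{proposition}

\begin{proof}
Let $\rho=\sqrt{|z|^2+N^2}$ and $\Omega=\{\rho<1\}$. This is a bounded convex domain, symmetric in $\zeta_1$. Let $u_i$ be $p$-harmonic for $g$ in $\Omega$, with boundary values $\max\{-1,\min\{1,i\zeta_1\}\}$. By (P1), the $u_i$ are odd and bounded by $1$, and in $\Omega\cap\bH$ they are nonnegative and nondecreasing in $i$. By (P3) they converge to an odd solution $u$. It is positive in $\Omega\cap\bH$ by the Harnack inequality.

Put $S(t)=\max_{\{\rho\le t\}}|u|$ for $0<t<1$. Corollary \ref{c.iter}, with $x_*=0$ and a fixed small $\ell$, gives
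\begin{equation}\label{e.S}
 ct^{k+3}\le S(t)\le Ct^{k-3}.
\end{equation}

Fix $t<1$ and $\varepsilon>0$. The function $z\mapsto u(tz)$ is $p$-harmonic for $g$, because $g(tz)=g(z)$. It is continuous on $\overline\Omega$, bounded by $S(t)$, and zero on $\{\zeta_1=0\}$. So for large $i$ it is at most $S(t)u_i+\varepsilon$ on $\partial(\Omega\cap\bH)$. Applying the comparison principle and passing to the limit, we get
\begin{equation}\label{e.dil}
 u(tz)\le S(t)\,u(z)\qquad(z\in\Omega\cap\bH,\ 0<t<1).
\end{equation}

Next we bound $S(t)$ for $t$ near $1$. Euler's identity gives $gz=z+N\nabla N=\rho\nabla\rho$ a.e. If $h'(t)=c\,t^{-3/(p-1)}$, it follows that
\[
 \sA_g\big(\nabla h(\rho)\big)=c^{p-1}\sqrt{\det g}\;\rho^{-4}z .
\]
This field is $|z|^{-4}z$ times a bounded function of $z/|z|$. Integration in polar coordinates shows that it is weakly divergence free in $\R^4\setminus\{0\}$, so $h(\rho)$ is $p$-harmonic there. Choose $t_*<1$ with $S(t_*)\le\frac12$, and choose $h$ of this form with $h(t_*)=\frac12$ and $h(1)=1$. By comparison, $|u_i|\le h(\rho)$ in $\{t_*<\rho<1\}$. As $h$ is increasing and concave,
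\begin{equation}\label{e.S1}
 S(t)\le h(t)\le1-h'(1)(1-t)\qquad(t_*\le t<1).
\end{equation}

Finally, let $t_i$ maximize $S(t)t^{-k-4}$ on $[1/i,1/2]$. By \eqref{e.S}, $t_i\to0$. The solutions $U_i(z)=u(t_iz)/S(t_i)$ satisfy
\[
 \max_{\{\rho\le1\}}|U_i|=1,\qquad\max_{\{\rho\le R\}}|U_i|\le R^{k+4}\quad\text{for }1\le R\le\frac1{2t_i}.
\]
By (P3), a subsequence converges to a nonzero odd entire solution $U$ satisfying \eqref{e.U1}. It is nonnegative in $\bH$, hence positive there. By \eqref{e.dil}, $U(tz)\le S(t)U(z)$ for all $z\in\bH$ and $t<1$. With \eqref{e.S} this gives \eqref{e.U2}. With \eqref{e.S1}, letting $t\uparrow1$, it gives \eqref{e.U3}, since $U$ is locally absolutely continuous on almost every ray.
\end{proof}

By \eqref{e.U1} and the Caccioppoli inequality,
\begin{equation}\label{e.Uen}
 \int_{B_R}|\nabla U|^p\le CR^{4+(k+3)p}\qquad(R\ge1).
\end{equation}

\subsection{Tubes and cutoff functions}

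Fix a nondegenerate compact interval $I_j'$ in the interior of $I_j$, and define
\[
 \Sigma_j=\{x\in\R^2\setminus\{0\}:x_1/|x|\in I_j'\},\qquad
 T_j=\{(x,\zeta):x\in\Sigma_j,\ |x|>1,\ r<|x|^{-a}\}.
\]
We call $T_j$ a \emph{tube}. The next two lemmas show that it is thin enough for $U$ to have finite energy on it, and thick enough for functions of finite energy to have a limit along it.

\begin{lemma}\label{l.tube}
For every $j$ we have $\int_{T_j}|\nabla U|^p<\infty$.
\end{lemma}

\begin{proof}
Let $x_*\in\Sigma_j$ with $|x_*|\ge1$. If $\ell=\varepsilon_j|x_*|$ with $\varepsilon_j>0$ small, then $b\equiv0$ on the set $Z$ of Corollary \ref{c.iter}. That corollary and \eqref{e.U1} give
\begin{equation}\label{e.edge}
 \sup_{B((x_*,0),t)}|U|\le C_j|x_*|^{7}\,t^{k-3}\qquad(0<t\le4|x_*|).
\end{equation}
For $t>\ell$, this estimate follows from \eqref{e.U1} alone.

For $R\ge1$, the set $T_j\cap\{R\le|x|\le2R\}$ is covered by at most $CR^{2+2a}$ balls of radius $2R^{-a}$, centered at points $(x_*,0)$ with $x_*\in\Sigma_j$ and $R\le|x_*|\le2R$. Apply the Caccioppoli inequality to each ball. By \eqref{e.edge} and \eqref{e.param},
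\[
 \int_{T_j\cap\{R\le|x|\le2R\}}|\nabla U|^p\le C_jR^{2+2a}R^{-a(4-p)}\big(R^{7-a(k-3)}\big)^p=C_jR^{2-2a-2p}.
\]
The exponent is negative, so we can sum over dyadic $R$.
\end{proof}

Let $P_j=T_j\cap\{|x|<2\}$ and $\Xi_t(x,\zeta)=(tx,t^{-a}\zeta)$. For $t\ge1$ we have $\Xi_tP_j\subset T_j$. Put
\[
 \mathfrak m_{j,t}(f)=\fint_{\Xi_tP_j}f=\fint_{P_j}f\circ\Xi_t,\qquad\sigma=\frac{2-2a}p-1=\frac{2-p}{2p}>0 .
\]

\begin{lemma}\label{l.limit}
For $f\in W^{1,p}_{\rm loc}(\R^4)$ and $1\le t\le t'$,
\[
 |\mathfrak m_{j,t'}(f)-\mathfrak m_{j,t}(f)|\le C_j\,t^{-\sigma}\|\nabla f\|_{L^p(T_j)} .
\]
\end{lemma}

\begin{proof}
On $P_j$ we have $|\partial_\tau\Xi_\tau|\le3$ for $\tau\ge1$, and $\Xi_\tau$ has Jacobian $\tau^{2-2a}$. By H\"older's inequality,
\[
 |\mathfrak m_{j,t'}(f)-\mathfrak m_{j,t}(f)|\le3\int_t^{t'}\Big(\fint_{\Xi_\tau P_j}|\nabla f|\Big)\dif\tau
 \le C_j\|\nabla f\|_{L^p(T_j)}\int_t^\infty\tau^{-1-\sigma}\dif\tau .\qedhere
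\]
\end{proof}

We measure perturbations of $U$ with the integrand
\[
 G(\xi)=G(z,\xi)=\big(|\nabla U(z)|+|\xi|\big)^{p-2}|\xi|^2,\qquad G(z,0)=0 .
\]
For this energy, the tubes can be separated from one another at finite cost.

\begin{lemma}\label{l.cut}
There are Lipschitz functions $\chi_j:\R^4\to[0,1]$ such that the sets $\{\chi_j>0\}$ are pairwise disjoint, $\chi_j=1$ on $T_j$ outside a bounded set, and $\int_{\R^4}G(\nabla\chi_j)<\infty$.
\end{lemma}

\begin{proof}
Choose $\vartheta_j\in C_c^\infty((0,1))$ with values in $[0,1]$, equal to $1$ near $I_j$, and with pairwise disjoint supports. Then $\beta\ne0$ on the compact set $J_j=\operatorname{supp}\vartheta_j'$. Set
\[
 \chi_j(z)=\min\{|z|,1\}\,\vartheta_j(x_1/|z|).
\]
Only the last assertion needs proof. Since $G(\xi)\le|\xi|^p$, the integral over $B_1$ is finite.

Outside $B_1$, we have $|\nabla\chi_j|\le C_j/|z|$, and $\nabla\chi_j$ vanishes unless $x_1/|z|\in J_j$. The metric $g$ is smooth near the compact set $\{|z|=1,\ x_1\in J_j\}$, because $b\ne0$ there. By (P4) and oddness, $|U|\ge c_j|\zeta_1|$ on this set. Hence \eqref{e.U3} and \eqref{e.U2} give
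\[
 |\nabla U(z)|\ge c\,\frac{|U(z)|}{|z|}\ge c_j|z|^{k-4}\,\frac{|\zeta_1|}{|z|}
 \qquad\text{for a.e. $z$ with }|z|>1,\ x_1/|z|\in J_j .
\]
Since $G(\xi)\le|\nabla U|^{p-2}|\xi|^2$, we conclude that
\[
 \int_{|z|>1}G(\nabla\chi_j)\le C_j\int_1^\infty R^{1-(k-4)(2-p)}\dif R\ \int_{\mathbb S^3}|\zeta_1|^{p-2}.
\]
Both factors are finite, because $(k-4)(2-p)=36$ and $p-2>-1$.
\end{proof}

\section{Proof of Theorem \ref{t.main}}\label{s.main}

\subsection{Smoothing the cone}

We use the following case of a theorem of Greene and Wu \cite{GW79}. Suppose that near each point of $\R^n$ the function $f-\eta|z|^2$ is convex for some $\eta>0$. Then, for every positive continuous function $\varepsilon$ on $\R^n$, there is a smooth $\tilde f$ with positive definite Hessian and $|\tilde f-f|<\varepsilon$.

\begin{lemma}\label{l.smooth}
There is a smooth $(L+3)$-Lipschitz function $\tilde N$ on $\R^4$, with positive definite Hessian, such that $\tilde g=g_{\tilde N}$ satisfies
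\begin{equation}\label{e.err}
 \int_{\R^4}|\tilde g-g|^2\,|\nabla U|^p<\infty .
\end{equation}
\end{lemma}

\begin{proof}
Let $f=N-\delta|z|+\delta\log\cosh|z|$. The function $\log\cosh|z|$ is smooth with positive definite Hessian. By \eqref{e.convex}, $f$ satisfies the hypothesis of the Greene--Wu theorem. Also $f-N$ is bounded and $|\nabla f-\nabla N|\le2e^{-2|z|}$, so $\int|\nabla f-\nabla N|^2|\nabla U|^p<\infty$ by \eqref{e.Uen}.

A convex function on $\R^4$ at bounded distance from $N$ is $(L+3)$-Lipschitz. If convex functions converge uniformly on an open set, their gradients converge almost everywhere on it. By dominated convergence, for each $i\ge1$ there is therefore $\varepsilon_i\in(0,1)$ with the following property. If $\tilde f$ is convex and $(L+3)$-Lipschitz, and $|\tilde f-f|<\varepsilon_i$ on $\{i-2<|z|<i+1\}$, then
\[
 \int_{\{i-1\le|z|\le i\}}|\nabla\tilde f-\nabla f|^2|\nabla U|^p\le2^{-i}.
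\]
Choose a positive continuous $\varepsilon$ which is at most $\varepsilon_i$ on the $i$-th of these open sets, and let $\tilde N$ be the resulting approximation of $f$. Since $|\tilde g-g|\le C|\nabla\tilde N-\nabla N|$, we obtain \eqref{e.err}.
\end{proof}

We have $I\le\tilde g\le(1+(L+3)^2)I$, so $\tilde g$ is complete and bi-Lipschitz to the Euclidean metric. The graph of $\tilde N$ has definite second fundamental form. By the Gauss equation, $\tilde g$ has positive sectional curvature.

\subsection{Prescribing the limits along the tubes}

For a finitely supported sequence $c=(c_j)$, put $\chi_c=\sum_jc_j\chi_j$. By Lemma \ref{l.cut} and the inequality $G(t\xi)\le\max\{1,t^2\}G(\xi)$,
\[
 \int_{\R^4}G(\nabla\chi_c)<\infty,\qquad|\chi_c-\chi_{c'}|\le\|c-c'\|_\infty .
\]
For $R\ge1$, let $v_{c,R}$ be $p$-harmonic \emph{for $\tilde g$} in $B_R$, with $v_{c,R}-U-\chi_c\in W^{1,p}_0(B_R)$. Extend it by $U+\chi_c$ outside $B_R$. The comparison principle gives
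\begin{equation}\label{e.contr}
 |v_{c,R}-v_{c',R}|\le\|c-c'\|_\infty .
\end{equation}

\begin{lemma}\label{l.energy}
There is $C_c<\infty$, independent of $R$, such that $w=v_{c,R}-U$ satisfies $\int_{\R^4}G(\nabla w)\le C_c$.
\end{lemma}

\begin{proof}
Use $w-\chi_c\in W_0^{1,p}(B_R)$ as a test function in the equation of $v_{c,R}$ for $\tilde g$ and in the equation of $U$ for $g$. Subtracting gives
\[
 \int_{B_R}\big\langle\sA_{\tilde g}(\nabla U+\nabla w)-\sA_{\tilde g}(\nabla U)+E,\ \nabla w-\nabla\chi_c\big\rangle=0 ,
\]
where $E=\sA_{\tilde g}(\nabla U)-\sA_g(\nabla U)$. We have $|E|\le C|\tilde g-g||\nabla U|^{p-1}$. By \eqref{e.A1},
\begin{align*}
 \int_{B_R}G(\nabla w)&\le C\int_{B_R}\big(|\nabla U|+|\nabla w|\big)^{p-2}|\nabla w||\nabla\chi_c|\\
 &\quad+C\int_{B_R}|\tilde g-g||\nabla U|^{p-1}\big(|\nabla w|+|\nabla\chi_c|\big).
\end{align*}
Apply \eqref{e.A2} to the first term and \eqref{e.A3} to the second. For small $\varepsilon$, the terms containing $G(\nabla w)$ are absorbed by the left-hand side, which is finite. This leaves
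\[
 \int_{B_R}G(\nabla w)\le C\int_{\R^4}G(\nabla\chi_c)+C\int_{\R^4}|\tilde g-g|^2|\nabla U|^p .
\]
The right-hand side is finite by \eqref{e.err}, and $w=\chi_c$ outside $B_R$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.main}]
Let $c$ be finitely supported and $w=v_{c,R}-U$. By Lemma \ref{l.energy} and \eqref{e.A4},
\begin{equation}\label{e.Lp}
 \int_X|\nabla w|^p\le2C_c+\int_X|\nabla U|^p\qquad\text{for every measurable }X\subset\R^4 .
\end{equation}
Taking $X=T_j$ and using Lemma \ref{l.tube}, we see that $\|\nabla w\|_{L^p(T_j)}$ is bounded independently of $R$. On $T_j$ we have $w=c_j$ outside a bounded set. Letting $t'\to\infty$ in Lemma \ref{l.limit} therefore gives
\begin{equation}\label{e.trace}
 |\mathfrak m_{j,t}(v_{c,R}-U)-c_j|\le C_{j,c}\,t^{-\sigma}\qquad(t\ge1),
\end{equation}
with $C_{j,c}$ independent of $R$.

By \eqref{e.Lp}, by \eqref{e.trace} with $j=t=1$, and by the Poincar\'e inequality, the family $(v_{c,R})_R$ is bounded in $W^{1,p}$ on each ball. By (P2), (P3) and a diagonal argument, there is a sequence $R_i\to\infty$ along which $v_{c,R_i}$ converges locally uniformly for every finitely supported rational $c$. The limit $v_c$ is $p$-harmonic for $\tilde g$ in $\R^4$.

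Both \eqref{e.contr} and \eqref{e.trace} pass to the limit. Thus, for every $j$,
\[
 |c_j-c_j'|=\lim_{t\to\infty}|\mathfrak m_{j,t}(v_c-v_{c'})|\le\sup_{\R^4}|v_c-v_{c'}|\le\|c-c'\|_\infty .
\]
This proves \eqref{e.iso} on a dense subset of $c_0$. Uniform limits of solutions are solutions, so the map extends to $c_0$ and \eqref{e.iso} is preserved.

It remains to check the growth. By \eqref{e.Lp}, \eqref{e.Uen} and weak lower semicontinuity,
\[
 \fint_{B_R}|\nabla v_0|^p\le CR^{(k+3)p}\qquad(R\ge1).
\]
The Poincar\'e inequality on the balls $B_{2^i}$ and a telescoping sum give $\fint_{B_R}|v_0|^p\le CR^{(k+4)p}$. By (P2), $|v_0|\le C(1+|z|)^{k+4}$. Since $k+4=\gamma$ and $v_c-v_0$ is bounded, every $v_c$ belongs to $\sH^p_\gamma(\R^4,\tilde g)$.

Finally, $c\mapsto v_c$ is continuous and injective on each compact cube $[0,1]^m\subset c_0$. It is therefore a homeomorphism of that cube onto its image.
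\end{proof}

\section{Proof of Theorem \ref{t.large}}\label{s.large}

Now let $p>2$, and write $\Delta_pv=\dv(|\nabla v|^{p-2}\nabla v)$ on $\R^2$. In this range a large gradient means a large conductivity. As a result, a rapidly growing planar solution can absorb a constant source through a correction that vanishes at infinity.

\subsection{Two barriers in the plane}

\begin{lemma}\label{l.barrier}
There are a homogeneous $p$-harmonic function $V$ on $\R^2$ and continuous functions $S^\pm\in W^{1,p}_{\rm loc}(\R^2)$ such that $S^-\le V\le S^+$, $S^\pm-V\to0$ at infinity, and, weakly,
\[
 \Delta_pS^+\le-(p-1),\qquad\Delta_pS^-\ge p-1 .
\]
\end{lemma}

\begin{proof}
Choose $k$ so large that $\kappa=(k-1)(p-2)\ge3$, and such that $\pi/(2\alpha(k))$ is an integer. The function $V=\varrho^k\omega_k(\varphi)$ of Lemma \ref{l.plane} is then single valued and $C^1$, hence $p$-harmonic on $\R^2$. The linearization of $\Delta_p$ at $V$ is
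\[
 \mathcal Lw=\dv\big(|\nabla V|^{p-2}A\nabla w\big),\qquad A=I+(p-2)\frac{\nabla V\otimes\nabla V}{|\nabla V|^2}.
\]
Let $\rho=|\nabla V|^{1/(k-1)}$. It is homogeneous of degree one, and smooth and positive away from $0$. By \eqref{e.ode} and \eqref{e.gradV},
\[
 \nabla\log\rho=\frac{D\,e_\varrho+(p-2)\sin\psi\cos\psi\;e_\varphi}{\varrho D}=\frac{p-1}{\varrho D}\,A^{-1}e_\varrho .
\]
Hence $|\nabla V|^{p-2}A\nabla\log\rho=q(x)\,x$, where $q>0$ is homogeneous of degree $\kappa-2$. Euler's identity gives
\[
 \mathcal L(\rho^{-1})=-\dv(\rho^{-1}q\,x)=-(\kappa-1)\rho^{-1}q\le-c|x|^{\kappa-3}.
\]
By Taylor's formula and homogeneity, for small $\eta>0$ we have
\[
 \Delta_p(V\pm\eta\rho^{-1})=\pm\eta\,\mathcal L(\rho^{-1})+O\big(\eta^2|x|^{\kappa-3}|x|^{-k-1}\big)\quad\text{on }\{\rho\ge1\}.
\]
Since $\kappa\ge3$, we can fix $\eta,\varepsilon_0>0$ such that $\pm\Delta_p(V\pm\eta\rho^{-1})\le-\varepsilon_0$ on $\{\rho\ge1\}$.

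Let $O=\{\rho<2\}$. For $\varepsilon>0$, let $Y^\pm\in V+W^{1,p}_0(O)$ solve $\Delta_pY^\pm=\mp\varepsilon$ in $O$. Then $Y^-\le V\le Y^+$. Testing with $Y^\pm-V$ gives $\|\nabla(Y^\pm-V)\|_p^{p-1}\le C\varepsilon$. Since $p>2$, Morrey's inequality allows us to fix $\varepsilon\le\varepsilon_0$ with $|Y^\pm-V|<\eta/4$ on $\overline O$. Define
\[
 S^+=\begin{cases}
 Y^++\frac34\eta,&\rho\le1,\\[2pt]
 \min\{Y^++\frac34\eta,\ V+\eta\rho^{-1}\},&1<\rho<2,\\[2pt]
 V+\eta\rho^{-1},&\rho\ge2 .
 \end{cases}
\]
The first entry of the minimum is strictly smaller near $\{\rho=1\}$, and the second is strictly smaller near $\{\rho=2\}$. So $S^+$ is locally either a weak solution of $\Delta_pS\le-\varepsilon$ or the minimum of two such functions. Hence $\Delta_pS^+\le-\varepsilon$ in $\R^2$.

Define $S^-$ in the same way from $Y^--\frac34\eta$ and $V-\eta\rho^{-1}$, with a maximum in place of the minimum. Then $\Delta_pS^-\ge\varepsilon$. Multiplying $V$ and $S^\pm$ by $((p-1)/\varepsilon)^{1/(p-1)}$ completes the proof.
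\end{proof}

\subsection{Construction of the solutions}

\begin{proof}[Proof of Theorem \ref{t.large}]
The Euler--Lagrange equation of \eqref{e.form} is
\begin{equation}\label{e.EL}
 \dv_x\big(|\nabla_xv|^{p-2}\nabla_xv\big)+\partial_y\big(|\partial_yv|^{p-2}\partial_yv\big)=0 .
\end{equation}
For $f\in\mathcal K$ we have $|(|f'|^{p-2}f')'|\le p-1$. By Lemma \ref{l.barrier}, $S^+(x)+f(y)$ is a supersolution of \eqref{e.EL}, and $S^-(x)+f(y)$ is a subsolution.

Minimize the energy on $B_R\times\bT$ with boundary values $V+f$ on $\partial B_R\times\bT$. The comparison principle holds on this cylinder by the usual test function argument, so the minimizer lies between $S^-+f$ and $S^++f$. Regard it as a periodic function of $y\in\R$ and let $R\to\infty$. By (P3) we obtain an entire solution $v_f$, periodic in $y$, with
\[
 S^-+f\le v_f\le S^++f .
\]
It satisfies \eqref{e.growth} with $\gamma$ equal to the degree of $V$. Moreover $v_f-V-f\to0$ as $|x|\to\infty$, uniformly in $y$. This gives $\sup|v_{f_1}-v_{f_2}|\ge\sup|f_1-f_2|$. Comparison on $B_R\times\bT$, with $R\to\infty$, gives the reverse inequality. Since $\mathcal K$ contains cubes of every finite dimension, so does $\sH^p_\gamma$.
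\end{proof}

\begin{proof}[Proof of Corollary \ref{c.forms}]
For $p<2$, take the $p$-Dirichlet energy of $\tilde g$ on $W^{1,p}(\R^4)$. For $p>2$, take \eqref{e.form} on $W^{1,p}(\R^3)$. In both cases use the Euclidean distance and Lebesgue measure.

The integrands are $p$-th powers of norms of the gradient, comparable to $|\nabla v|^p$. Hence the forms are closed, regular, Markovian, strongly local and strongly subadditive. Clarkson's inequalities hold for $L^p$ spaces with values in a Hilbert space, and by Minkowski's inequality they pass to sums of two energies. So both are strongly local $p$-energy forms in the sense of \cite{CY25}. Conditions (VD), (RVD) and (PI) are the Euclidean ones, (CS) holds with Lipschitz cutoff functions, and (TJ) and (UJS) are trivial because the jump measure is zero.

Assertion (1) follows from Theorems \ref{t.main} and \ref{t.large}. Their proofs also give two entire solutions $u,v$ such that $w=u-v$ is bounded and nonconstant. For $p<2$ take $v_c$ and $v_0$ with $c=(1,0,0,\dots)$. For $p>2$ take $v_f$ and $v_0$ with $f$ nonconstant. The function $w-\inf w$ is a nonnegative difference of two entire solutions, and its infimum is zero. A scale invariant Harnack inequality on $B_R$, with $R\to\infty$, would force it to vanish. This proves (2).
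\end{proof}

\appendix
\section{Useful inequalities}\label{s.app}

\begin{lemma}
Let $1<p<2$, $I\le g\le\Lambda I$, $P,\xi,\eta\in\R^n$, $0<\varepsilon\le1$ and $0\le d\le d_0$. Put $G(\xi)=(|P|+|\xi|)^{p-2}|\xi|^2$. Then
\begin{gather}
\begin{aligned}
 \langle\sA_g(P+\xi)-\sA_g(P),\xi\rangle&\ge c\,G(\xi),\\
 |\sA_g(P+\xi)-\sA_g(P)|&\le C(|P|+|\xi|)^{p-2}|\xi|,
\end{aligned}\label{e.A1}\\
 (|P|+|\xi|)^{p-2}|\xi||\eta|\le\varepsilon G(\xi)+\varepsilon^{-1}G(\eta),\label{e.A2}\\
 d\,|P|^{p-1}|\xi|\le\varepsilon G(\xi)+C_{\varepsilon}\,d^2|P|^p,\label{e.A3}\\
 |\xi|^p\le2G(\xi)+|P|^p.\label{e.A4}
\end{gather}
The constants depend only on $n,p,\Lambda,d_0$ and, where indicated, on $\varepsilon$.
\end{lemma}

\begin{proof}
For $g=I$, \eqref{e.A1} is standard; see \cite{DE08}. The general case follows by applying it to $g^{-1/2}P$ and $g^{-1/2}\xi$.

Inequality \eqref{e.A2} is clear if $|\eta|\le\varepsilon|\xi|$. Otherwise $|\xi|<|\eta|/\varepsilon$. Since $t\mapsto(|P|+t)^{p-2}t$ is increasing, the left-hand side is then at most $\varepsilon^{-1}(|P|+|\eta|/\varepsilon)^{p-2}|\eta|^2\le\varepsilon^{-1}G(\eta)$.

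If $0<|\xi|\le|P|$, then $G(\xi)\ge\frac12|P|^{p-2}|\xi|^2$. In this case \eqref{e.A3} is Young's inequality with exponent $2$, and \eqref{e.A4} is trivial. If $|\xi|>|P|$, then $G(\xi)\ge\frac12|\xi|^p$, which gives \eqref{e.A4}. Young's inequality with exponents $p$ and $p'=p/(p-1)$ then gives \eqref{e.A3}, because $p'>2$ and so $d^{p'}\le d_0^{p'-2}d^2$.
\end{proof}

\end{document}
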